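# Private Interior Points and Thresholds: The Optimal Sample Complexity and Its Leading Constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an efficient $(\varepsilon,\delta)$-differentially private algorithm that always finds an interior point of $O(\varepsilon^{-1}\log^*N\cdot\log(1/\delta))$ records from an ordered domain of size $N$. This removes a factor of $\log(1/\delta)$ from the bound of Cohen, Lyu, Nelson, Sarlós and Stemmer. A slightly refined form of our bound is optimal up to an absolute constant. For very small $\delta$, a second algorithm attains the optimal leading constant. We also determine the sample complexity of privately PAC learning thresholds, properly or improperly, up to a constant factor.

## 1. Introduction

Write $[N]=\{0,\dots,N-1\}$. Two datasets in $[N]^n$ are *neighbors* if they differ in one record. An algorithm $A$ is $(\varepsilon,\delta)$-*private* if
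$$\Pr[A(S)\in E]\le e^\varepsilon\Pr[A(S')\in E]+\delta$$
for all neighbors $S,S'$ and all events $E$.

An *interior point* of $S$ is any $y$ with $\min S\le y\le\max S$. Let $n^*(N,\varepsilon,\delta,\beta)$ be the least $n$ for which some $(\varepsilon,\delta)$-private algorithm returns an interior point of every $S\in[N]^n$ with probability at least $1-\beta$. Bun, Nissim, Stemmer and Vadhan [BNSV15] introduced this problem and showed that it is equivalent to proper private learning of thresholds.

### 1.1 Previous results

Let $L=\log^*N$. Beimel, Nissim and Stemmer [BNS13] gave the first bound with dependence $2^{O(L)}$ on the domain. Later upper bounds are as follows.

| Source | Number of records |
|---|---|
| Bun et al. [BNSV15] | $\tilde O(2^L\log(1/\delta)/\varepsilon)$ |
| Kaplan et al. [KLMNS20] | $\tilde O(L^2\log(1/\delta)/\varepsilon)$ and $\tilde O(L^{1.5}\log^{1.5}(1/\delta)/\varepsilon)$ |
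| Cohen et al. [CLNSS23] | $O(L\log^2(L/(\beta\delta))/\varepsilon)$ |
| **This paper** | $O(L\log(2+\varepsilon/\delta)/\varepsilon)$, with $\beta=0$ |

To our knowledge, the bounds of [KLMNS20] and [CLNSS23] were the best known. For constant $\varepsilon$ and $\delta=2^{-L}$, for example, they all give $\tilde O(L^3)$. We show that the answer there is $\Theta(L^2)$.

A lower bound of $\Omega(L)$ was proved for interior points in [BNSV15], and for improper learning by Alon, Livni, Malliaris and Moran [ALMM19]. For improper learning to error $\alpha$, the best lower bounds we know of are $\Omega(L/(\alpha\varepsilon))$, due to Dharangutte and Sanyal [DS26], and $\Omega(\min\{\log N,\log(\varepsilon/\delta)\}/(\alpha\varepsilon))$ [BNS19, FX15].

### 1.2 Results

Throughout, $0<\varepsilon\le1$ and $\delta>0$, and $\ln^{(j)}$ is the $j$-fold iterated logarithm. Put
$$\lambda=\ln(\varepsilon/\delta),\qquad k=\max\{j:\ln^{(j)}N\ge\lambda\},\qquad \mu=\ln^{(k+1)}N .$$
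We assume that $\lambda$ exceeds a sufficiently large absolute constant and that $N\ge\varepsilon/\delta$. Then
$$1\le k\le \log^*N,\qquad k=\log^*N-\log^*(\varepsilon/\delta)+O(1),\qquad 0<\mu<\lambda .$$
All implied constants are absolute.

**Theorem 1 (optimal order).** There is an $(\varepsilon,\delta)$-private algorithm that takes $n=O(k\lambda/\varepsilon)$ records, always returns an interior point, and runs in expected time $\mathrm{poly}(n,\log N)$. If $\delta\le\varepsilon/k^2$, then for every $0\le\beta\le1/2$,
$$n^*(N,\varepsilon,\delta,\beta)=\Theta(k\lambda/\varepsilon).$$

The last row of the table follows for all $N\ge2$ and $0<\delta<1$: decrease $\delta$ and enlarge the domain, if necessary, to meet our assumptions.

**Theorem 2 (leading constant).** Let $0<\beta\le1/2$ and
$$\eta=\sqrt{\frac{k\ln(k\lambda/\varepsilon)+\ln(1/\beta)}{\lambda}} .$$
If $\eta$ is at most a sufficiently small absolute constant, then
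$$n^*(N,\varepsilon,\delta,\beta)=(1\pm O(\eta))\,\frac{k\lambda+\mu}{\varepsilon}.$$

In particular, fix $\varepsilon$ and $\beta$, and let $\delta\to0$ with $k\ln k=o(\ln(1/\delta))$. Then
$$n^*\sim\frac1\varepsilon\sum_{j=1}^{k+1}\min\{\ln(\varepsilon/\delta),\ \ln^{(j)}N\}.$$

For the last result, the *thresholds* are the functions $c_u(x)=\mathbf 1[x\le u]$ with $u\in[N]$. An $(\alpha,\beta)$-*learner* receives i.i.d. examples from an arbitrary distribution, labeled by an arbitrary threshold. With probability at least $1-\beta$, it outputs a Boolean function of error at most $\alpha$. It is *proper* if its output is always a threshold. Privacy is required on all labeled datasets.

**Theorem 3 (learning).** Let $0<\alpha\le1/8$, $0<\beta\le1/4$ and $\delta\le\varepsilon/k^2$. The optimal sample complexity of an $(\varepsilon,\delta)$-private $(\alpha,\beta)$-learner for thresholds on $[N]$, proper or improper, is
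$$\Theta\!\left(\frac{k\lambda}{\alpha\varepsilon}+\frac{\log(1/\beta)}{\alpha}\right).$$

We do not claim that the algorithm of Theorem 2 is efficient. The leading constant outside the range of that theorem remains open.

### 1.3 What is new and what is borrowed

The new results are the upper bounds in Theorems 1 and 2, the resulting learner, and the improper lower bound in Theorem 3.

Both algorithms use the heavy-path domain reduction of [KLMNS20], including their idea of stopping at a node with two heavy children.

For Theorem 1, we follow [CLNSS23] in deleting a random number of records to synchronize two neighboring executions. They compute on a slice of random size. Synchronization may then need $\log(1/\delta)$ attempts, and each attempt costs privacy. We compute on a slice of *fixed* size and then discard an *unused buffer* of random size. An extra record then either has no effect on the slice or is absorbed at once by the buffer. We also use the observation of Ghazi et al. [GKKMS24] that subsampling turns one-sided privacy into privacy.

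Theorem 2 uses an exponential mechanism [MT07] with an inverse-sensitivity score (see [AD20]) and a small data-dependent support, as in [BNS13]. The new ingredient is a bound on the number of outputs that the deterministic recursion can produce near a given dataset.

The interior-point lower bound combines the construction of [BNSV15] with group privacy. We regard its order of magnitude as essentially known. We recall a bound of this form from the survey [V17], and a similar calculation appears in [ST26, §5]. We prove it here because we need the exact constant.

The improper lower bound comes from a direct reduction that needs no Ramsey theory. It uses an augmented-index distribution in the spirit of [FX15]. Stemmer and Tsfadia [ST26] also decode an improper predictor, for a different class.

The only outside results used in the proofs are the Chernoff and Azuma inequalities.

## 2. Folding a dataset

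In this section datasets are multisets, and $S+x$ is $S$ with one more copy of $x$. Let $\operatorname{trim}_m(S)$ be $S$ with its $m$ largest elements deleted. For $1\le m\le|S|$, the following facts are immediate.

* **(T1)** $\operatorname{trim}_m(S+x)=\operatorname{trim}_m(S)+x'$ for some $x'$.
* **(T2)** If $x$ is at least the $m$-th largest element of $S$, then $\operatorname{trim}_m(S+x)=\operatorname{trim}_{m-1}(S)$.

To a domain $[M]$ we associate the complete binary tree of depth $h=\lceil\log_2M\rceil$ with leaves $[2^h]$. We identify a node with its interval of leaves and use the following notation.

* $S(v)$ is the number of elements of $S$ in the node $v$.
* For an internal node $v$ with children $v_0,v_1$, its *split* is $\operatorname{sp}_S(v)=\min\{S(v_0),S(v_1)\}$.
* The *landmarks* of $v$ are its least leaf $\operatorname{lo}(v)$, the least leaf $\operatorname{mid}(v)$ of its right child, and its greatest leaf $\operatorname{hi}(v)$. If $v$ is a leaf, all three equal $v$.
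* For a leaf $z$, the node $z|_\ell$ is its ancestor at depth $\ell$.
* $\pi_z(x)\in[h+1]$ is the depth of the lowest common ancestor of the leaves $z$ and $x$.

If $\operatorname{sp}_S(v)\ge1$, then $\operatorname{mid}(v)$ is an interior point of $S$.

Fix an integer $r\ge1$. Call $S$ *$r$-thin* if $|S|>r$ and every split is at most $r$. Call a node $v$ *heavy* if $S(v)>r$.

If $S$ is $r$-thin, no two heavy nodes are disjoint, because their lowest common ancestor would have split greater than $r$. So the heavy nodes form a path from the root. We call the last node of this path the *tip*, and any leaf in the tip a *guide*. Given a guide $z$, the *fold* of $S$ is
$$F_r(S)=\operatorname{trim}_r(\pi_z(S)).$$
It is a multiset of $|S|-r$ elements of $[h+1]$.

**Lemma 4.** Let $S$ be $r$-thin, with guide $z$.

(a) $F_r(S)$ does not depend on the choice of guide. The $r$ deleted values are images of elements in the tip.

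(b) If $R\subseteq S$ and $|R|>r$, then $R$ is $r$-thin and $z$ is a guide of $R$.

(c) If $\ell$ is an interior point of $F_r(S)$, then $v=z|_\ell$ is the unique heavy node at depth $\ell$, and some landmark of $v$ is an interior point of $S$.

*Proof.* (a) The number of elements of $F_r(S)$ that are at least $\ell$ equals
$$(S(z|_\ell)-r)_+ .\tag{1}$$
Down to the depth of the tip, $z|_\ell$ is the same for all guides. Below that depth, (1) is zero. This proves the first claim. The tip contains more than $r$ elements, and they have larger $\pi_z$-values than all other elements. This proves the second.

(b) Splits only decrease on passing to $R$. The tip of $R$ is heavy for $S$, so it contains $z$.

(c) Since $\ell\le\max F_r(S)$, formula (1) shows that $v$ is heavy. If some element of $S$ lies to the left of $v$, then $\operatorname{lo}(v)$ is interior. If some element lies to the right, then $\operatorname{hi}(v)$ is interior. If $v$ is a leaf, it belongs to $S$.

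In the remaining case, $v$ is internal and contains all of $S$. Since $\ell\ge\min F_r(S)$, some $x\in S$ has $\pi_z(x)\le\ell$. This $x$ lies in the child of $v$ that does not contain $z$. That child is not heavy, so it does not contain all of $S$. Thus $\operatorname{sp}_S(v)\ge1$, and $\operatorname{mid}(v)$ is interior. ∎

Repeated folding produces domains of sizes $N_0=N$ and $N_{j+1}=\lceil\log_2N_j\rceil+1$. If $N_j\le2x$ and $\ln x\ge6$, then $N_{j+1}\le3+\log_2x\le2\ln x$. Hence $N_j\le2\ln^{(j)}N$ for $j\le k$, and
$$N_k\le2e^\mu\le 2e^\lambda,\qquad N_{k+1}\le2\lambda.\tag{2}$$

## 3. The upper bound in Theorem 1

Let $t=\lceil\log_2((k+1)e^\lambda)\rceil$ and $\gamma=2^{1-t}$. By (2), $N_k\le2^t$.

Define $\rho(0)=0$, and $\rho(c)=\min\{1,2^{c-t}\}$ for integers $c\ge1$. This function is nondecreasing, and
$$\rho(1)=\gamma,\qquad \rho(c+1)\le2\rho(c)\ \ (c\ge1),\qquad\rho(c)=1\ \ (c\ge t).\tag{3}$$
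Let $\nu$ be the distribution on $\{1,\dots,t\}$ given by $\nu(g)=2^{g-1}/(2^t-1)$. Then
$$\nu(1)\le\gamma,\qquad\nu(g)=2\nu(g-1)\ \ (2\le g\le t).\tag{4}$$
Write $S_\ge(y)$ for the number of elements of $S$ that are at least $y$, and define $S_\le(y)$ similarly.

### 3.1 The recursion

For $0\le j\le k$, the algorithm $A_j$ takes a multiset $S$ over $[N_j]$ of size at least $m_j=(3(k-j)+4)t$.

**Algorithm $A_k(S)$.** Output an interior point $y$ of $S$ with probability proportional to $2^{\min\{S_\le(y),\,S_\ge(y)\}}$.

**Algorithm $A_j(S)$, for $j<k$.**

1. Let $Z_S=\sum_v\rho(\operatorname{sp}_S(v))$, where the sum is over internal nodes. Select at most one node, choosing $v$ with probability $\rho(\operatorname{sp}_S(v))/\max\{1,Z_S\}$. If a node $v$ is selected, output $\operatorname{mid}(v)$ and stop. With the remaining probability $(1-Z_S)_+$, continue.
2. Draw $G\sim\nu$ and let $R=\operatorname{trim}_{t+G}(S)$.
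3. Compute $\ell=A_{j+1}(F_t(R))$. Let $v$ be the node at depth $\ell$ with $R(v)>t$.
4. With probability $\rho(S_\ge(\operatorname{hi}(v)))$, output $\operatorname{hi}(v)$. Otherwise, with probability $\rho(S_\ge(\operatorname{mid}(v)))$, output $\operatorname{mid}(v)$. Otherwise output $\operatorname{lo}(v)$.

Given $v$, Step 4 depends only on the $t$ largest elements of $S$. These form the fixed-size slice, and the next $G$ elements form the buffer.

**Lemma 5.** $A_j$ is well defined and always outputs an interior point of $S$.

*Proof.* We use downward induction on $j$. The claim is clear for $j=k$, and for any output made in Step 1.

If Step 2 is reached, then $Z_S<1$, so all splits are less than $t$. Hence $S$ and $R$ are $t$-thin, and $|F_t(R)|\ge m_j-3t=m_{j+1}$. By induction, $\ell$ is an interior point of $F_t(R)$. By Lemma 4(c), the node $v$ exists and is unique, and one of its landmarks $y^*$ is an interior point of $R$.

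All elements deleted in Step 2 are at least $y^*$, so $\rho(S_\ge(y^*))=1$. Step 4 tries the landmarks in decreasing order. Its output $y$ therefore satisfies $y\ge y^*\ge\min S$. Also, either $y=\operatorname{lo}(v)\le y^*$ or $\rho(S_\ge(y))>0$. In both cases $y\le\max S$. ∎

### 3.2 One-sided privacy

The multiplicative constant in the next lemma does not grow with the depth of the recursion.

**Lemma 6.** If $|S|\ge m_j$, then for every $x\in[N_j]$ and every event $E$,
$$\Pr[A_j(S+x)\in E]\le4\Pr[A_j(S)\in E]+(k-j+3)\gamma .$$

*Proof.* Write $S'=S+x$. We use downward induction on $j$.

**The case $j=k$.** Adding $x$ multiplies the weight of each interior point of $S$ by 1 or 2. The total weight does not decrease, and a median alone has weight at least $2^{|S|/2}\ge2^{2t}$. Each new interior point has weight 2. The new points therefore have total probability at most $2N_k/2^{2t}\le\gamma$. This proves the claim for $j=k$.

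Now let $j<k$.

**Step 1.** Adding $x$ increases each split by 0 or 1, so $Z_{S'}\ge Z_S$. The only node whose split can change from 0 to 1 is the deepest ancestor of $x$ that meets $S$. By (3),
$$\Pr_{S'}[\text{stop in Step 1 with output in }E]\le2\Pr_S[\text{stop in Step 1 with output in }E]+\gamma.\tag{5}$$
If $Z_{S'}\ge1$, we are done. So assume $Z_{S'}<1$, in which case $S'$ is $t$-thin.

**Steps 2–4.** Let $C$ and $C'$ be the probabilities that Steps 2–4 produce an output in $E$ when run on $S$ and on $S'$, respectively. We claim that
$$C'\le4C+(k-j+2)\gamma.\tag{6}$$
Let $C_g,C'_g$ be the same probabilities conditioned on $G=g$, and let $R_g,R'_g$ be the corresponding multisets in Step 2.

*Case I: $x$ is at most the $t$-th largest element of $S$.* Then $\rho(S'_\ge(y))=\rho(S_\ge(y))$ for every $y$. Indeed, both sides equal 1 if $y\le x$, and the two counts agree if $y>x$.

Fix a guide $z$ of $S'$. By Lemma 4(b), it is a guide of both $R_g$ and $R'_g$. Applying (T1) twice gives $F_t(R'_g)=F_t(R_g)+x''$ for some $x''$. By Lemma 4(c), both executions take $v=z|_\ell$. So they apply the same randomized map to $\ell$ to produce their outputs. Condition on the coins of that map and apply the induction hypothesis. This gives
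$$C'_g\le4C_g+(k-j+2)\gamma .$$
Averaging over $g$ proves (6).

*Case II: $x$ exceeds the $t$-th largest element of $S$.* By (T2), $R'_g=R_{g-1}$ for $g\ge2$. So $v$ has the same distribution in the execution on $S'$ with $G=g$ as in the execution on $S$ with $G=g-1$.

Fix $v$. By (3), adding $x$ raises each acceptance probability $p$ in Step 4 to at most $2p+\gamma$. It does not raise any rejection probability. Thus $C'_g\le2C_{g-1}+2\gamma$ for $g\ge 2$. By (4),
$$C'\le\gamma+\sum_{g=2}^t2\nu(g-1)\cdot2C_{g-1}+2\gamma\le4C+3\gamma .$$
This implies (6), because $j<k$.

Finally, multiply (6) by $1-Z_{S'}$, use $1-Z_{S'}\le1-Z_S\le1$, and add (5). ∎

### 3.3 The final algorithm

Let $n=\lceil9(3k+5)t/\varepsilon\rceil$. Given $n$ records, draw $G\sim\nu$ and run $A_0$ on a uniformly random subset of $m_0-1+G$ of the records. By Lemma 5, the output is always an interior point.

To prove privacy, fix neighbors $S,S'$ and an event $E$. For each value of $G$, the differing record is sampled with probability at most $p=\varepsilon/9$.

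Let $Q_g$ be the probability of $E$ when $A_0$ is run on a random subset of $m_0-1+g$ of the $n-1$ common records. Put $Q=\sum_g\nu(g)Q_g$. Let $P_0$ be the probability that the differing record is not sampled and the output lies in $E$. Then $P_0$ is the same for $S$ and $S'$, and $P_0\ge(1-p)Q$.

If the differing record is sampled and $G=g$, the rest of the sample is a random subset of $m_0-2+g$ common records. By Lemma 6 and (4),
$$\begin{aligned}
\Pr_S[E]&\le P_0+p\Big(\nu(1)+\sum_{g=2}^t\nu(g)\big(4Q_{g-1}+(k+3)\gamma\big)\Big)\\
&\le P_0+8pQ+p(k+4)\gamma\\
&\le\Big(1+\frac{8p}{1-p}\Big)\Pr_{S'}[E]+p(k+4)\gamma .
\end{aligned}$$
Here $8p/(1-p)\le\varepsilon$, and
$$p(k+4)\gamma\le\frac{2(k+4)}{9(k+1)}\,\varepsilon e^{-\lambda}\le\delta .$$
So the algorithm is $(\varepsilon,\delta)$-private.

If $k+1\le e^\lambda$, then $t=O(\lambda)$ and $n=O(k\lambda/\varepsilon)$. Otherwise $1/\delta<(k+1)/\varepsilon$. In that case we instead output one of $\lceil1/\delta\rceil$ records, chosen uniformly, which is $(0,\delta)$-private.

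For the running time, fewer than $n$ nodes have positive split at each level of the recursion. The weight function in $A_k$ is constant on each of $O(n)$ intervals. All probabilities are rationals with $\mathrm{poly}(n,\log N)$ bits. This proves the upper bound in Theorem 1. ∎

## 4. The upper bound in Theorem 2

To reach the leading constant, we can spend only about $\lambda/\varepsilon$ records per fold. We therefore run the recursion deterministically and make a single private selection.

Take $\eta$ as in Theorem 2; we may assume $\eta\le1/4$. Set
$$\varepsilon_1=(1-2\eta)\varepsilon,\qquad\bar n=\frac{4k\lambda}\varepsilon,\qquad K=2\lambda(4\bar n)^{k+1},\qquad a=\Big\lceil\frac1{\eta\varepsilon}\ln\frac{2K}{\beta\eta\varepsilon}\Big\rceil,$$
$$r=a+\lceil\lambda/\varepsilon_1\rceil,\qquad r_0=a+\lceil\mu/\varepsilon_1\rceil,\qquad n=2a+kr+r_0 .$$
Since $\eta\ge\lambda^{-1/2}$, we have $\ln(2K/(\beta\eta\varepsilon))=O(\eta^2\lambda)$. Hence $a=O(\eta\lambda/\varepsilon)$, and
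$$n\le(1+O(\eta))\,\frac{k\lambda+\mu}\varepsilon .$$
In particular, $n\le\bar n$ when $\eta$ is small enough. We show that $n$ records suffice.

### 4.1 A deterministic procedure

For $T\in[N]^n$, define $D(T)$ as follows. Let $T_0$ be $T$ with its $a$ smallest and $a$ largest elements deleted.

**Descent.** For $j=0,\dots,k-1$, the multiset $T_j$ lies in $[N_j]$ and has $(k-j)r+r_0>r$ elements.

* If $T_j$ is not $r$-thin, let $v$ be the first node, in some fixed order, with split greater than $r$. Set $y_j=\operatorname{mid}(v)$ and end the descent. The two children of $v$ are the *key nodes* of level $j$.
* If $T_j$ is $r$-thin, set $T_{j+1}=F_r(T_j)$. The tip of $T_j$ is the *key node* of level $j$.

If the descent reaches level $k$, then $|T_k|=r_0$. In that case set $y_k=\operatorname{mid}(v)$, where $v$ is the deepest node that contains all of $T_k$. In every case, the descent ends with an interior point of the current multiset.

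**Ascent.** Given an interior point $y_{j+1}$ of $T_{j+1}$, consider the heavy node of $T_j$ at depth $y_{j+1}$. Let $y_j$ be its least landmark that is an interior point of $T_j$. Such a landmark exists by Lemma 4(c). Finally, put $D(T)=y_0$.

Every key node of level $j$ contains more than $r$ elements of $T_j$. Since $D(T)$ is an interior point of $T_0$, we also have
$$T_\le(D(T))>a\quad\text{and}\quad T_\ge(D(T))>a.\tag{7}$$

### 4.2 Counting outputs

For a nonempty set $U\subseteq[N]$, define
$$U_0=U,\qquad U_{j+1}=\{\pi_z(x):z,x\in U_j\}\subseteq[N_{j+1}].$$
These sets are monotone in $U$. At most $|U_j|-1$ nodes have two children that both meet $U_j$. The pairs with $z=x$ contribute one further value to $U_{j+1}$. Hence $|U_{j+1}|\le|U_j|$.

Say that $T$ is *anchored* in $U$ if every key node of every level $j$ meets $U_j$. An anchored $T$ is *loosely* anchored if its descent reaches level $k$ and $T_k$ is disjoint from $U_k$. Otherwise it is *firmly* anchored.

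Let $\operatorname{out}(U)$ be the number of elements of $T$ outside $U$, counted with multiplicity.

**Lemma 7.** Let $|U|\le n$.

(a) $D$ takes at most $K$ values on datasets firmly anchored in $U$, and at most $Ke^\mu$ values on datasets anchored in $U$.

(b) If $T$ is loosely anchored in $U$, then $\operatorname{out}(U)\ge r_0$.

(c) If $T$ is not anchored in $U$, then $\operatorname{out}(U)>r$. If, in addition, $T$ is loosely anchored in some $V\supseteq U$, then $\operatorname{out}(U)\ge r+r_0$.

*Proof.* (a) For either family of datasets, let $Y_j$ be the set of values of $y_j$ that occur.

Let $j<k$. If the descent ends at level $j$, then $y_j=\operatorname{mid}(v)$ for a node $v$ whose children both meet $U_j$. Otherwise the tip contains some $z\in U_j$, and $y_j$ is a landmark of $z|_\ell$ for some $\ell\in Y_{j+1}$. Therefore
$$|Y_j|\le n+3n|Y_{j+1}|\le4n\max\{1,|Y_{j+1}|\}.$$

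By (2), we always have $|Y_k|\le N_k\le2e^\mu$. For a firmly anchored dataset, $y_k=\operatorname{mid}(v)$ for a node $v$ that contains a point of $U_k$. For that family, therefore, $|Y_k|\le nN_{k+1}\le2\lambda n$. Both bounds follow, since $n\le\bar n$.

(b) Let $\operatorname{out}_j(U)$ count the elements of $T_j$ outside $U_j$, so that $\operatorname{out}_0(U)\le\operatorname{out}(U)$. Suppose that level $j$ is folded and that its tip contains some $z\in U_j$. By Lemma 4(a), we may use $z$ as the guide. Since $\pi_z$ maps $U_j$ into $U_{j+1}$,
$$\operatorname{out}_{j+1}(U)\le\operatorname{out}_j(U).\tag{8}$$
If $T$ is loosely anchored, (8) holds for all $j<k$. So $r_0=\operatorname{out}_k(U)\le\operatorname{out}(U)$.

(c) Let $j$ be the first level with a key node disjoint from $U_j$. Applying (8) at the earlier levels gives $\operatorname{out}(U)\ge\operatorname{out}_j(U)>r$.

Now suppose that $T$ is also loosely anchored in $V\supseteq U$. Then level $j$ is folded, and we may fold it using a guide $z\in V_j$. By Lemma 4(a), the $r$ deleted values come from elements of the tip. All of those elements lie outside $U_j$. Elements of $U_j\subseteq V_j$ are mapped into $V_{j+1}$. Hence
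$$\operatorname{out}_{j+1}(V)\le\operatorname{out}_j(U)-r .$$
Applying (8) to $V$ at the later levels gives $r_0=\operatorname{out}_k(V)\le\operatorname{out}(U)-r$. ∎

### 4.3 The mechanism

For $S\in[N]^n$, let $\operatorname{supp}S$ be its set of values. Let $d_S(y)$ be the least Hamming distance from $S$ to a dataset $T\in[N]^n$ that is anchored in $\operatorname{supp}S$ and has $D(T)=y$. Fix such a closest $T$ and call it the *witness* of $y$. If there is none, put $d_S(y)=\infty$. Define
$$\omega(d)=\exp\big(-\eta\varepsilon\min\{d,a\}-\varepsilon_1(d-a)_+\big),\qquad\omega(\infty)=0 .$$

**The mechanism outputs $y$ with probability $\omega(d_S(y))/W_S$, where $W_S=\sum_y\omega(d_S(y))$.**

The slow initial decay of $\omega$ makes $W_S$ insensitive to a single record. This avoids the usual factor of two in the exponential mechanism.

By Lemma 7(c), $S$ is anchored in its own support. So $d_S(D(S))=0$ and $W_S\ge1$. Put $\tau=2K\omega(a)$. The choice of $a$ gives $\tau\le\beta\eta\varepsilon$.

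**Accuracy.** Separate the points $y$ according to whether their witnesses are firmly or loosely anchored. By Lemma 7(a) and (b),
$$\sum_{y:\,d_S(y)\ge a}\omega(d_S(y))\le K\omega(a)+Ke^\mu\omega(r_0)\le\tau.\tag{9}$$
By (7), every $y$ with $d_S(y)<a$ is an interior point of $S$. So the failure probability is at most $\tau\le\beta$.

**Privacy.** Let $S,S'$ be neighbors, and let $U$ be the set of values of their $n-1$ common records. Call $y$ *fragile* if it has a witness for $S$ and that witness is not anchored in $U$.

The witness of $y$ has $\operatorname{out}(U)\le d_S(y)+1$. By Lemma 7(c), a fragile $y$ has $d_S(y)\ge r$. If its witness is also loosely anchored in $\operatorname{supp}S$, then
$$d_S(y)\ge r+r_0-1\ge r+\mu/\varepsilon_1 .$$
By Lemma 7(a),
$$\sum_{y\text{ fragile}}\omega(d_S(y))\le K\omega(r)+Ke^\mu\cdot e^{-\mu}\omega(r)\le\tau e^{-\lambda}\le\delta.\tag{10}$$

If $y$ has a witness and is not fragile, that witness is also anchored in $\operatorname{supp}S'\supseteq U$. So $d_{S'}(y)\le d_S(y)+1$. Since $\eta\varepsilon\le\varepsilon_1$, every non-fragile $y$ satisfies
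$$\omega(d_S(y))\le e^{\varepsilon_1}\omega(d_{S'}(y)).\tag{11}$$

If $d_S(y)<a$, then $y$ is not fragile, and (11) holds with $\eta\varepsilon$ in place of $\varepsilon_1$. Together with (9) and $W_{S'}\ge1$, this gives
$$W_S\le e^{\eta\varepsilon}W_{S'}+\tau\le(e^{\eta\varepsilon}+\eta\varepsilon)W_{S'}\le e^{2\eta\varepsilon}W_{S'} .$$
By symmetry, $W_{S'}\le e^{2\eta\varepsilon}W_S$. Combining this with (10), (11) and $W_S\ge1$, we get for every event $E$
$$\Pr_S[E]\le e^{\varepsilon_1+2\eta\varepsilon}\Pr_{S'}[E]+\delta=e^\varepsilon\Pr_{S'}[E]+\delta .$$
This proves the upper bound in Theorem 2. ∎

## 5. The matching lower bound for interior points

Put $\kappa=\delta/(e^\varepsilon-1)\le e^{-\lambda}$. The privacy inequality is equivalent to $\Pr_S[E]+\kappa\le e^\varepsilon(\Pr_{S'}[E]+\kappa)$. So for datasets that differ in at most $d$ records,
$$\Pr_S[E]+\kappa\le e^{\varepsilon d}\big(\Pr_{S'}[E]+\kappa\big).\tag{12}$$

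Let $p(M,n)$ be the supremum, over $(\varepsilon,\delta)$-private algorithms on $[M]^n$, of the worst-case probability of returning an interior point. It is nonincreasing in $M$ and nondecreasing in $n$.

**Lemma 8** (following [BNSV15]). For integers $M,n,r\ge1$ and $b\ge2$:

(a) $p(M,n)\le e^{\varepsilon n}(1/M+\kappa)$.

(b) $p(b^M,n+r)\le p(M,n)+e^{\varepsilon r}(1/b+\kappa)$.

*Proof.* (a) On any fixed input, some $y\in[M]$ is output with probability at most $1/M$. Apply (12) to the dataset consisting of $n$ copies of $y$.

(b) Identify $[b^M]$ with the strings $[b]^M$ in lexicographic order. Let $A$ be a private algorithm for $n+r$ such strings. Given $(\ell_1,\dots,\ell_n)\in[M]^n$, do the following.

1. Draw a uniform string $z$.
2. Let $x_i$ consist of the first $\ell_i$ digits of $z$, followed by zeros.
3. Run $A$ on $x_1,\dots,x_n$ and $r$ copies of $z$, obtaining $y$.
4. Output the length of the longest common prefix of $y$ and $z$, capped at $M-1$.

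This algorithm is private for each fixed $z$, and hence it is private.

If $y$ is an interior point, the output is at least $\min_i\ell_i$. Let $\ell=\max_i\ell_i$. The output exceeds $\ell$ only if $y$ and $z$ agree in digit $\ell+1$. If the $r$ copies of $z$ were replaced by the zero string, the input of $A$ would be independent of that digit. Agreement would then have probability $1/b$. Apply (12) for each $z$ and average. The true probability of agreement is at most $e^{\varepsilon r}(1/b+\kappa)$, and (b) follows. ∎

**Proposition 9.** Let $\sigma=\ln(20(k+1)\lambda)$. If $p(N,n)\ge1/2$, then
$$\varepsilon n\ge k(\lambda-\sigma-1)+(\mu-\sigma-1)_+ .$$

*Proof.* In this proof put
$$r=\lfloor(\lambda-\sigma)/\varepsilon\rfloor,\qquad r_0=\lfloor(\mu-\sigma)/\varepsilon\rfloor,\qquad b=\lfloor e^\lambda/(2\lambda)\rfloor .$$
The claim is trivial if $r\le0$, so assume $r\ge1$. Let $M_0=N$ and $M_{j+1}=\lfloor\ln M_j/\ln b\rfloor$, so that $b^{M_{j+1}}\le M_j$.

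We claim that $M_j\ge\max\{1,\ \ln^{(j)}N/(2\lambda)\}$ for $j\le k$. This is clear for $j=0$. Suppose it holds for some $j<k$, and put $x=\ln^{(j+1)}N\ge\lambda$. Then
$$\frac{\ln M_j}{\ln b}\ge\frac{x-\ln(2\lambda)}{\lambda-\ln(2\lambda)}\ge\frac x\lambda\ge1 .$$
Taking the floor loses at most a factor of two, which proves the claim.

We now have $1/b+\kappa\le5\lambda e^{-\lambda}$ and $1/M_k+\kappa\le5\lambda e^{-\mu}$. Hence both $e^{\varepsilon r}(1/b+\kappa)$ and $e^{\varepsilon r_0}(1/M_k+\kappa)$ are at most $1/(4(k+1))$.

If $r_0\ge1$, apply Lemma 8(a) to $(M_k,r_0)$ and then apply Lemma 8(b) $k$ times. This gives $p(N,kr+r_0)\le1/4$.

Otherwise, apply Lemma 8(a) to $(M_{k-1},r)$, using $M_{k-1}\ge b$, and then apply Lemma 8(b) $k-1$ times. This gives $p(N,kr)\le1/4$.

In both cases $n>kr+(r_0)_+$, and the proposition follows. ∎

**Completing Theorem 1.** If $\delta\le\varepsilon/k^2$, then $\sigma+1\le\ln k+\ln(40e\lambda)\le3\lambda/4$. Hence
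$$n^*(N,\varepsilon,\delta,1/2)\ge\frac{k\lambda}{4\varepsilon}.\tag{13}$$

**Completing Theorem 2.** We have $(k+1)(\sigma+1)=O(\eta^2\lambda)$. So Proposition 9 gives $\varepsilon n^*\ge k\lambda+\mu-O(\eta^2\lambda)$. ∎

## 6. Proof of Theorem 3

### 6.1 Upper bound

We use a variant of the reduction in [BNSV15]. Let $n$ be the number of records in Theorem 1, and take $s=\lceil\max\{2n,8\ln(1/\beta)\}/\alpha\rceil$ examples.

Replace each positive example by its point and each negative example by $0$. Run the algorithm of Theorem 1 on the $n$ largest of these numbers, obtaining $y$. Output $c_y$.

Changing one example replaces at most one element of this multiset. The output distribution of our algorithm depends only on the multiset, so the learner is private.

Let $c_u$ be the target. We always have $y\le u$, so the error is the mass of $(y,u]$. If $[0,u]$ has mass at most $\alpha$, we are done. Otherwise, let $u'$ be the largest point for which $[u',u]$ has mass greater than $\alpha$. By the Chernoff bound, at least $n$ examples fall in $[u',u]$, except with probability $e^{-\alpha s/8}\le\beta$. In that event $y\ge u'$, and the error is at most $\alpha$.

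### 6.2 Lower bound

Fix a private $(\alpha,\beta)$-learner, possibly improper, that uses $s$ examples.

The term $\log(1/\beta)/\alpha$ is classical. Put mass $2\alpha$ on the point $1$ and the rest on $0$. The targets $c_0$ and $c_1$ cannot be distinguished unless $1$ is sampled. So $\beta\ge(1-2\alpha)^s/2$, and $s=\Omega(\log(1/\beta)/\alpha)$.

Let $n=\lceil12\alpha s\rceil$. Since $\lambda$ is large, it remains to prove that $n=\Omega(k\lambda/\varepsilon)$.

For distributions $Q_1,\dots,Q_n$ on labeled examples, let $\mathcal M(Q_1,\dots,Q_n)$ run the learner on $s$ independent examples. Each example is the point $0$ with label $1$ with probability $1-4\alpha$. Otherwise it is drawn from $Q_i$ for a uniformly random $i$.

**Lemma 10.** $\mathcal M$ is $(\varepsilon,\delta)$-private when each $Q_i$ is regarded as one record.

*Proof.* Fix an index $i$ and an event $E$. The number $J$ of examples drawn from $Q_i$ is binomial, with mean at most $1/3$. Hence
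$$\mathbb E\,e^{\varepsilon J}\le e^{(e^\varepsilon-1)/3}\le e^{2\varepsilon/3},\qquad\mathbb E\,e^{-\varepsilon J}\ge e^{-\varepsilon/3}.$$
Let $P_0$ be the probability of $E$ given $J=0$. It does not depend on $Q_i$.

Given the set of positions drawn from $Q_i$, the sample can be coupled with a sample conditioned on $J=0$ so that the two differ only in those positions. Applying (12) in both directions and averaging gives
$$e^{-\varepsilon/3}(P_0+\kappa)\le\Pr[E]+\kappa\le e^{2\varepsilon/3}(P_0+\kappa).$$
So changing $Q_i$ changes $\Pr[E]+\kappa$ by a factor of at most $e^\varepsilon$, as required. ∎

Let $m,w$ be positive integers with $2^{mw}\le N$. Identify $[2^{mw}]$ with bit strings made of $m$ blocks of width $w$, indexed by $[m]$.

For a string $z$ and a block $\ell$, define a distribution $Q_{z,\ell}$ on labeled examples. Choose a uniform position $i$ in block $\ell$. Then choose $x$ uniformly among the strings that first differ from $z$ at position $i$. Label it by $c_z(x)$, which equals $z_i$.

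Call block $\ell$ *good* for a hypothesis $g$ if $g$ has error at most $1/4$ on $Q_{z,\ell}$. The learner's guarantee and averaging give the following.

**(G)** For all $z$ and all $\ell_1,\dots,\ell_n\in[m]$, with probability at least $3/4$, some $\ell_i$ is good for $g=\mathcal M(Q_{z,\ell_1},\dots,Q_{z,\ell_n})$.

**Lemma 11.** Let $w\ge8$. Fix $g$ and the blocks of $z$ before block $\ell$, and choose block $\ell$ uniformly. Then block $\ell$ is good for $g$ with probability at most $e^{-w/1152}$.

*Proof.* For $0\le i\le w$, let $X_i\in[-\frac12,\frac12]$ be the average of $g-\frac12$ over the strings that share their first $\ell w+i$ bits with $z$. This is a martingale. Its increments $\Delta_i=X_i-X_{i-1}$ satisfy $|\Delta_i|\le\frac12$. Put $\theta_i=2z_{\ell w+i}-1$.

The average of $g-\frac12$ over the strings that first differ from $z$ at position $\ell w+i$ is $X_{i-1}-\Delta_i$. The error of $g$ on those strings is therefore $\frac12-\theta_i(X_{i-1}-\Delta_i)$. So the block is good exactly when
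$$B:=\sum_{i=1}^w\theta_i(X_{i-1}-\Delta_i)\ge\frac w4 .$$

Now use $|\Delta_i|\le\frac18+2\Delta_i^2$ and $\Delta_i^2=X_i^2-X_{i-1}^2-2X_{i-1}\Delta_i$. They give
$$B\le\frac w8+\frac12+\sum_{i=1}^wX_{i-1}(\theta_i-4\Delta_i).$$
The terms of the last sum are martingale differences bounded by $3/2$. If the block is good, that sum is at least $w/8-1/2\ge w/16$. By Azuma's inequality, this has probability at most
$$\exp\Big(-\frac{(w/16)^2}{2w(3/2)^2}\Big)=e^{-w/1152}.\qquad∎$$

**The case $k\le2$.** Take $m=1$ and $w=\lfloor\log_2N\rfloor\ge\lambda$. Use (12) to compare the input $(Q_{z,0},\dots,Q_{z,0})$ of $\mathcal M$ with a fixed input, and average over a uniform $z$. By (G) and Lemma 11,
$$\frac34\le e^{\varepsilon n}\big(e^{-w/1152}+\kappa\big)\le2e^{\varepsilon n-\lambda/1152}.$$
Thus $n=\Omega(\lambda/\varepsilon)=\Omega(k\lambda/\varepsilon)$.

**The case $k\ge3$.** Take $m=w=\lfloor\sqrt{\log_2N}\rfloor$. We solve the interior point problem on $[m]$. Given $(\ell_1,\dots,\ell_n)$, draw a uniform $z$ and compute $g=\mathcal M(Q_{z,\ell_1},\dots,Q_{z,\ell_n})$. Output the largest block that is good for $g$, or $0$ if there is none. By Lemma 10, this algorithm is $(\varepsilon,\delta)$-private.

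By (G), the output is at least $\min_i\ell_i$ with probability at least $3/4$. The hypothesis $g$ depends on $z$ only through the blocks up to $\max_i\ell_i$. By Lemma 11 and a union bound, some later block is good with probability at most $me^{-w/1152}\le1/4$. So the output is an interior point with probability at least $1/2$.

Since $\ln\ln N\le m\le N$, the parameter $k$ of the domain $[m]$ lies between $k-2$ and $k$. By (13),
$$n\ge\frac{(k-2)\lambda}{4\varepsilon}\ge\frac{k\lambda}{12\varepsilon}.$$
This completes the proof of Theorem 3. ∎
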